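\documentclass[a4paper,10pt]{amsart}
\usepackage[a4paper,hmargin=27mm,vmargin=31mm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\hypersetup{hidelinks}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\renewcommand{\labelenumi}{\arabic{enumi}.}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lessapprox}
\newcommand{\ges}{\gtrapprox}
\DeclareMathOperator{\lcm}{lcm}

\title[Sum-free subsets and the exponent $1/7$]{A lower bound with exponent $1/7$ for sum-free subsets of sets of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every $\eps>0$ and all large $N$, any $N$ positive integers include a sum-free subset with at least $N/3+N^{1/7-\eps}$ elements. This improves the exponent $1/117$ announced by Han and Zhong.
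\end{abstract}
\maketitle

\section{Introduction}\label{s1}

A set of integers is called \emph{sum-free} if the equation $x+y=z$ has no solution in it, the case $x=y$ included. Write $\mathsf S(N)$ for the minimum, over all sets of $N$ positive integers, of the size of a largest sum-free subset. The survey of Tao and Vu (\cite{TVS}) describes this problem and its relatives.

The bound $\mathsf S(N)\ge N/3$ goes back to Erd\H{o}s (\cite{Erdos}) in 1965. It was raised to $(N+1)/3$ by Alon and Kleitman (\cite{AK}) and, for $N\ge3$, to $(N+2)/3$ by Bourgain (\cite{Bourgain}). Eberhard, Green and Manners (\cite{EGM}) showed in 2014 that $\mathsf S(N)=N/3+o(N)$, and Zhang (\cite{Zhang}) reduced the error term to $O(N/\log N)$.

In 2025, Bedert (\cite[Theorem 1.2]{Bedert}) proved that the excess $\mathsf S(N)-N/3$ is $\gg\log\log N$. Han and Zhong (\cite[Theorem 1.1]{HZ1}) replaced this by $\sqrt{\log N}$, and Hokanson announced $\exp((\log N)^a)$ for every $a<1/5$ (see \cite[Section 1]{HZ2}). Most recently, Han and Zhong (\cite[Theorem 1.1 and Remark 1.2]{HZ2}) obtained $N^{1/10000}\le \mathsf S(N)-N/3\ll N^{64/65}$ for large $N$, and announced that a longer argument gives the exponents $1/117$ and $5/8$. We raise the lower exponent to $1/7-o(1)$.

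\begin{theorem}\label{t1}
For every $\eps>0$ and all sufficiently large $N$, we have
\[
 \mathsf S(N)\ge N/3+N^{1/7-\eps}.
\]
\end{theorem}

The order of magnitude of the excess is not determined here. A natural goal is the lower bound $N^{1/2-o(1)}$, which our method does not reach.

In Section \ref{s2}, we deduce Theorem \ref{t1} from three lemmas. A counterexample gives a function $G(x)=\sum_m\chi(m)u(mx)/m$ that is never very negative and is large on some set $X$. If $p\equiv2\pmod3$ is prime and $p\theta\in X$, then the terms with $p\mid m$ make a large negative contribution to $G(\theta)$. We show that the other terms usually cannot make up for it. The Fourier expansion and its M\"obius inversion are due to Bourgain (\cite{Bourgain}), and the reduction to sets with small elements is due to Bedert (\cite{Bedert}). A minimal counterexample, a majorant with nonnegative Fourier coefficients and the primes $p\equiv2\pmod3$ are also used in \cite{HZ2}, where the contradiction comes from counting points on lines.

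Section \ref{s3} collects arithmetic estimates. In Section \ref{s4}, we choose $X$ by adapting the arguments of Bateman and Katz (\cite{BK}) on additively nonsmoothing sets and the method of Katz and Koester (\cite{KK}). Sections \ref{s5} and \ref{s6} treat the terms with small and large $m$, respectively.

\section{Proof of the main theorem}\label{s2}

Let $\mu$ be the Haar probability measure on $\T=\mathbb R/\Z$, let $e(x)=e^{2\pi ix}$, and let $\|x\|$ be the distance from $x$ to $\Z$. Integrals are over $\T$ unless indicated otherwise, and null sets are ignored. We write $\tau$ for the divisor function, $\mathsf v_p$ for the $p$-adic valuation and $\chi$ for the nonprincipal character modulo $3$. For $d\in\N$, put $\Pi_d\phi(x)=d^{-1}\sum_{dy=x}\phi(y)$, so that $\widehat{\Pi_d\phi}(t)=\widehat\phi(dt)$.

For the rest of the paper, we fix $0<\eps<1/100$ and assume that $\mathsf S(N)<N/3+N^{1/7-\eps}$ for an infinite sequence of $N$. All objects may depend on $N$, and we pass to subsequences freely. The notation $U\les V$ means $U\le N^{o(1)}V$, uniformly in any other variables, and $U\approx V$ means $U\les V\les U$. By \emph{dyadic decomposition} we mean splitting the values of a function into $O(\log N)$ dyadic ranges, after discarding those below $N^{-20}$, and applying the pigeonhole principle.

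Among the sets of $N$ positive integers with no sum-free subset larger than $\mathsf S(N)$, choose $A$ with $\max A$ minimal. Put
\[
 L=N^{1/7},\qquad K=4LN^{-\eps},\qquad u(x)=\sum_{a\in A\cup(-A)}e(ax).
\]
Then $u$ is real and even, and $u*u=u$. Each set $\{a\in A:ax\in[1/3,2/3)\}$ is sum-free, so
\begin{equation}\label{e1}
 G(x):=\frac{2\pi}{\sqrt3}\sum_{a\in A}\Bigl(\frac13-\one_{[1/3,2/3)}(ax)\Bigr)
 =\sum_{m\ge1}\frac{\chi(m)}m\,u(mx)\ge-K,
\end{equation}
where the series converges in $L^2$. Let $Q$ be the power of $2$ in $[N^{400},2N^{400})$. Applying Parseval's identity to each frequency of $u$ separately, we get
\begin{equation}\label{e2}
 \Bigl\|\sum_{n\ge Q}\frac{c_n}n\,u(nx)\Bigr\|_2\le N^{-150}\quad\text{whenever }|c_n|\le\tau(n).
\end{equation}

We now construct a majorant. By M\"obius inversion and \eqref{e2}, there are $c_d\in\{0,\pm1\}$ such that $u(x)=\sum_{d<Q}c_dG(dx)/d+E_1(x)$ with $\|E_1\|_2\le N^{-150}$. Since $|G|\le G+2K$, the even function
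\begin{equation}\label{e3}
 W(x)=\sum_{d<Q}\frac{G(dx)+2K}d+|E_1(x)|
\end{equation}
satisfies $W\ge|u|$ and $W\ge|G|$. For $n<Q$, the coefficient of $u(nx)$ in the sum in \eqref{e3} is $n^{-1}\sum_{m\mid n}\chi(m)\ge0$. Hence
\[
 W(x)=K_*+\sum_{t}w(t)e(tx)+E(x),\qquad K_*\approx K,\quad\|E\|_2\le N^{-100},
\]
where $w$ is even, is supported on $\{\pm na:1\le n<Q,\ a\in A\}$, and satisfies
\[
 \one_{A\cup(-A)}\le w\les1,\qquad\sum_tw(t)\les N.
\]
The operators $\Pi_d$ and convolution with $W$ have norm at most $N$ on $L^2$, and all functions against which we integrate have $L^2$ norm at most $N^{10}$. Thus $E$ contributes $O(N^{-50})$ to each application of Parseval's identity below, and we suppress these terms.

Put $\Phi=W*W$ and $\|\phi\|_w^2=\sum_tw(t)|\widehat\phi(t)|^2\les\|\phi\|_2^2$. Since $K^6\le N$, we have
\begin{equation}\label{e4}
 \int W\les K,\qquad\int W^2\les N,\qquad\int\Phi^2\les N,\qquad\int\Phi\cdot(\Phi*\Phi)\les N.
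\end{equation}
Parseval's identity also gives
\begin{equation}\label{e5}
 \|\phi\|_w^2\le\int(W*|\phi|)|\phi|,\qquad
 \Bigl|\int(W*\phi_1)\phi_2\Bigr|\les K\|\phi_1\|_1\|\phi_2\|_1+\|\phi_1\|_w\|\phi_2\|_w.
\end{equation}
If $W\ge Y\ge L$ on a set $X$, then $Y\mu(X)\le\int_XW\les K\mu(X)+N^{1/2}\|\one_X\|_w$, whence
\begin{equation}\label{e6}
 Y^2\mu(X)^2\les N\int_XW*\one_X.
\end{equation}
This is a dual form of an observation of Roth (\cite{Roth}).

Call $(X,Y)$ a \emph{heavy pair} if $X=-X\subset\T$, $W\ge Y>0$ on $X$, and $Y^2\mu(X)\ges N$. By \eqref{e4} and the bound $|W-E|\les N$, every heavy pair satisfies
\[
 \mu(X)\approx N/Y^2\quad\text{and}\quad N/K\les Y\les N.
\]
A set of integers is \emph{dissociated} if its finite subsets have distinct sums. The next lemma is proved in Section \ref{s4}.

\begin{lemma}\label{l1}
After passing to a subsequence, there are a heavy pair $(X,Y)$ with $G\ge Y$ on $X$, an integer $d\ge1$ and an even function $\nu\ge0$ with the following properties.
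\begin{enumerate}
\item We have $\int\nu\le4$ and $\one_X/\mu(X)\les\nu\les(Y/N)\Pi_d\Phi$.
\item We have $\widehat\nu\ge0$ and $\sum_t\widehat\nu(t)\les Y$. Moreover, $\sum_{t\in\mathcal D}\widehat\nu(t)\les1$ for every dissociated set $\mathcal D$.
\item Suppose that, along some subsequence, $(X_1,Y_1)$ and $(X_2,Y_2)$ are heavy pairs and $V>0$ satisfies $\int\min\{Y_1Y_2\one_{X_1}*\one_{X_2},V\}^2\ges N$. Then $V\ges N^2/(K^2Y)$ along that subsequence.
\end{enumerate}
\end{lemma}

With $X$ and $Y$ as in Lemma \ref{l1}, we set
\[
 K_0=\max\{1,N/Y\},\qquad\lambda=L^3K_0^{1/2},\qquad P=Y/\lambda,\qquad M_1=L^2K_0^{1/2}N^{\eps}.
\]
Then
\begin{equation}\label{e7}
 K_0\approx N/Y\les K,\qquad L^{5/2}\le P\les L^4,\qquad\mu(X)\approx N/(P\lambda)^2.
\end{equation}
Let $\PP$ be the set of primes $p\equiv2\pmod3$ in $(P,2P]$. The prime number theorem in progressions gives $\#\PP\approx P$. Choose $x\in X$ and $p\in\PP$ uniformly and independently, and then choose $\theta$ uniformly among the $p$ solutions of $p\theta=x$ in $\T$. Given $p$, the point $\theta$ has density $\one_X(p\theta)/\mu(X)$. For $M\in\N$, define
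\[
 R_M=\frac1M\sum_{\substack{M\le m<2M\\p\nmid m}}|u(m\theta)|.
\]
The following two lemmas are proved in Sections \ref{s5} and \ref{s6}.

\begin{lemma}\label{l2}
There is no subsequence along which $M\le M_1$ and $\E\min\{R_M,\lambda\}\ges\lambda$.
\end{lemma}

\begin{lemma}\label{l3}
There is no subsequence along which $M_1\le M<Q$ and $\E\min\{R_M,\lambda\}\ges\lambda$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t1}]
Since $\chi(p)=-1$, the terms of \eqref{e1} with $p\mid m$ contribute $-G(p\theta)/p$ to $G(\theta)$. Therefore
\[
 \sum_{p\nmid m}\frac{\chi(m)}m\,u(m\theta)=G(\theta)+\frac{G(x)}p\ge\frac\lambda2-K.
\]
By \eqref{e2}, the sum of the terms with $m\ge Q$ has mean square at most $N^{-300}/\mu(X)=o(1)$. So with probability at least $1/2$ we have $\sum_MR_M\ge\lambda/3$, where $M$ runs over $1,2,4,\dots,Q/2$. It follows that $\E\min\{R_M,\lambda\}\gg\lambda/\log N$ for one of these $M$. This contradicts Lemma \ref{l2} or Lemma \ref{l3}.
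\end{proof}

\section{Estimates for divisors and prime multiples}\label{s3}

For $b,b'\in\N$, put $h(b,b')=\max\{b,b'\}/\gcd(b,b')$. Let $F_J(y)=\sum_{|m|<J}(1-|m|/J)e(my)$ be the Fej\'er kernel. We need two published estimates. Rudin's inequality (\cite{Rudin}; see also \cite[Section 3]{Bedert}) states that
\[
 \Bigl\|\sum_{t\in\mathcal D}c_te(tx)\Bigr\|_q\ll\sqrt q\,\Bigl(\sum_{t\in\mathcal D}|c_t|^2\Bigr)^{1/2}
\]
for every dissociated set $\mathcal D$ and every $q\ge2$. Dyer and Harman (\cite{DH}) proved that every set $B$ of $n\ge3$ positive integers satisfies
\[
 \sum_{b,b'\in B}\frac{\gcd(b,b')}{\sqrt{bb'}}\ll n\exp\Bigl(\frac{C\log n}{\log\log n}\Bigr)
\]
with an absolute constant $C$. We use them in the following form.

\begin{lemma}\label{l4}
\leavevmode
\begin{enumerate}
\item If $\|\phi\|_\infty\le N^{O(1)}$ and $\|\phi\|_1\le a$, where $a\ge N^{-O(1)}$, then $\sum_{t\in\mathcal D}|\widehat\phi(t)|^2\les a^2$ for every dissociated set $\mathcal D$.
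\item Let $\beta\colon\N\to[0,\infty)$ be supported on $N^{O(1)}$ points, and put $\Gamma=(\max\beta)\sum_b\beta(b)$. Then $\sum_{b,b'}\beta(b)\beta(b')/h(b,b')\les\Gamma$. For every $J\in\N$, we also have
\[
 \sum_{t\in\N}\Bigl(\sum_{m=1}^J\beta(mt)\Bigr)^2\les J\Gamma
 \quad\text{and}\quad
 \Bigl\|\sum_b\beta(b)\bigl(F_J(bx)-1\bigr)\Bigr\|_2^2\les J\Gamma.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. By duality, the sum is $\ll q\|\phi\|_{q/(q-1)}^2$. For $q=\log N$, this norm is $O(a)$.

2. Put each $b$ into a random set independently with probability $\beta(b)/\max\beta$, apply the bound of Dyer and Harman, and take expectations. This gives the first estimate. The other two follow on expanding the squares, because at most $J/h(b,b')$ pairs $m,m'\in\{1,\dots,J\}$ satisfy $m/m'=b/b'$.
\end{proof}

The minimality of $\max A$ is used only in the next lemma. Its proof is Bedert's dense model argument (\cite[Sections 5 and 6]{Bedert}); compare \cite[Section 3]{HZ2}.

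\begin{lemma}\label{l5}
If $w(t)\ne0$, then $t$ has $\les K^2$ prime divisors.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be a maximal dissociated subset of $A$, and let $D=\#\mathcal D$. Lemma \ref{l4}.1 applied to $u$ gives $D\les K^2$, and every $a\in A$ is a combination of $\mathcal D$ with coefficients $0,\pm1$. It suffices to show that $\max A\le(8D)^D$, since then $\log|t|\les K^2$.

Suppose otherwise, and take a prime $q$ with $2\max A<q<4\max A$. Dirichlet's approximation theorem gives an integer $1\le\xi<q$ with $\|\xi a/q\|\le1/(8D)$ for all $a\in\mathcal D$. So for each $a\in A$ there is an integer $a'\equiv\xi a\pmod q$ with $|a'|\le q/8<\max A$. The numbers $|a'|$ are nonzero and distinct, since $q>2\max A$. If $a+b=c$ in $A$, then $a'+b'=c'$, so one of $|a'|,|b'|,|c'|$ is the sum of the other two. Hence sum-free subsets of $\{|a'|:a\in A\}$ pull back to sum-free subsets of $A$. This contradicts the choice of $A$.
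\end{proof}

Define
\[
 \Psi=\frac1{\#\PP}\sum_{p\in\PP}\Pi_pW\ge0\quad\text{and}\quad\psi(b)=\frac1{\#\PP}\sum_{p\in\PP}w(pb).
\]
Apart from the contribution of $E$, we have $\Psi(x)=K_*+\sum_b\psi(b)e(bx)$.

\begin{lemma}\label{l6}
The pairs $(b,p)\in\N\times\PP$ with $w(pb)\ne0$ can be divided into two types so that each integer equals $pb$ for $O(\log N)$ pairs of type $1$, and each $b$ occurs in $O(\log N)$ pairs of type $2$.
\end{lemma}

\begin{proof}
Consider the graph formed by the edges $\{b,pb\}$. It has $N^{O(1)}$ vertices. As in the usual edge isoperimetric inequality, any $n$ vertices span at most $n\log_2n$ edges. Indeed, for $n\ge2$, split them into two nonempty parts of sizes $n_1\le n_2$ by a threshold on some valuation $\mathsf v_p$. The edges between the parts form a matching, and $n_1\log_2n_1+n_2\log_2n_2+n_1\le n\log_2n$, so induction applies. We can therefore delete the vertices one at a time so that each has degree $O(\log N)$ when it is deleted. Give $(b,p)$ type $1$ if $pb$ is deleted before $b$, and type $2$ otherwise.
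\end{proof}

Give $(-b,p)$ the same type as $(b,p)$, and split $\psi=\psi_1+\psi_2$ according to type. Lemmas \ref{l5} and \ref{l6} imply
\begin{equation}\label{e8}
 \psi_1\les1,\qquad\sum_b\psi_1(b)\les\frac NP,\qquad\psi_2\les\frac1P,\qquad\sum_b\psi_2(b)\les\frac{K^2N}P.
\end{equation}

\section{Proof of Lemma \ref{l1}}\label{s4}

We make two extremal choices and then construct $\nu$ as an average of autocorrelations.

\begin{proof}[Proof of Lemma \ref{l1}]
Since $\int W^2\ge\int u^2=2N$, dyadic decomposition shows that heavy pairs exist. Consider the limits of $\log Y/\log N$ over all heavy pairs defined along subsequences. A diagonal argument shows that the set of these limits is closed. Pass to a subsequence on which its largest element is attained, say by $(X_0,Y_0)$. From now on, every heavy pair $(X_1,Y_1)$ has $Y_1\les Y_0$.

Call $s>0$ \emph{popular} for two heavy pairs $(X_1,Y_1)$ and $(X_2,Y_2)$ if
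\begin{equation}\label{e9}
 \Omega=\{y\in\T:s\le\one_{X_1}*\one_{X_2}(y)<2s\}\quad\text{satisfies}\quad(sY_1Y_2)^2\mu(\Omega)\ges N.
\end{equation}
Since $s\mu(\Omega)\le\mu(X_1)\mu(X_2)$, this forces $s\ges1/N$.

There is a popular number that is $\les1/Y_0$. To see this, let $\phi=Y_0^2\one_{X_0}*\one_{X_0}\le\Phi$. By \eqref{e6}, we have $\int W\phi\ges N$. Hence there is a set $\{Y'\le W<2Y',\ Z'\le\phi<2Z'\}$ whose measure $a$ satisfies $Y'Z'a\ges N$. Both $Y'^2a$ and $Z'^2a$ are $\les N$ by \eqref{e4}, so both are $\approx N$. Thus $Z'\approx Y'\les Y_0$, and $Z'/Y_0^2$ is popular.

By a second diagonal argument, pass to a subsequence with a popular $s$ for which $\lim\log s/\log N$ is smallest. Then $s\les1/Y_0$, and every popular number along a further subsequence is $\ges s$. Let $(X_1,Y_1)$, $(X_2,Y_2)$ and $\Omega$ be as in \eqref{e9} for this $s$.

\begin{claim}\label{c1}
There is an even function $\nu_0\ge0$ with $\widehat{\nu_0}\ge0$ such that
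\[
 \int\nu_0\le4,\qquad\sum_t\widehat{\nu_0}(t)\le\frac2s,\qquad\nu_0\les\frac\Phi{sN},\qquad\int\Phi\nu_0\ges\frac1s,
\]
and $\sum_{t\in\mathcal D}\widehat{\nu_0}(t)\les1$ for every dissociated set $\mathcal D$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c1}]
Put $Z=sY_1Y_2$, $I=N/(ZY_2)^2$ and $r=\one_{X_2}*\one_{X_2}$. We have $\one_\Omega\le\Phi/Z$ and $r\le\Phi/Y_2^2$. So \eqref{e4} and \eqref{e9} give $\mu(\Omega)\approx N/Z^2$ and
\begin{equation}\label{e10}
 \iint_{\Omega^2}r(y-y')\,dy\,dy'\les I.
\end{equation}
For $x\in X_1$, let $\deg(x)=\mu\{y\in\Omega:y-x\in X_2\}$. Its mean over $X_1$ is
\[
 d_0\approx s\mu(\Omega)/\mu(X_1)\approx1/(sY_2^2),
\]
and \eqref{e10} gives $\int_{X_1}\deg^2\les I\approx d_0^2\mu(X_1)$. Discarding the points with $\deg(x)<d_0/2$ and decomposing dyadically, we find $X_1'\subset X_1$ with $\mu(X_1')\approx\mu(X_1)$ on which $\deg\approx d_0$. For $y,y'\in\Omega$, define
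\[
 C_y=\{x\in X_1':y-x\in X_2\},\qquad\omega(y,y')=\mu(C_y\cap C_{y'}),
\]
and put
\[
 \nu_0=\frac1{s^2\mu(\Omega)}\int_\Omega\one_{C_y}*\one_{-C_y}\,dy.
\]
This function is even, and $\widehat{\nu_0}\ge0$. Since $\mu(C_y)<2s$, we have $\int\nu_0\le4$ and $\sum_t\widehat{\nu_0}(t)=\nu_0(0)\le2/s$. The bound on dissociated sets follows from Lemma \ref{l4}.1, applied to each $\one_{C_y}$ with $a=2s$. Each $x$ lies in $C_y$ for a set of $y$ of measure $\les d_0$, whence
\[
 \nu_0\les\frac{d_0\,\one_{X_1}*\one_{X_1}}{s^2\mu(\Omega)}\les\frac\Phi{sN}.
\]

It remains to bound $\int\Phi\nu_0$ from below. We have $\iint_{\Omega^2}\omega=\int_{X_1'}\deg^2\approx I$ and $\omega(y,y')\le r(y-y')$. Fix $c>0$, and let $r_-=r\one_{\{r\le sN^{-c}\}}$. There is $c'>0$ such that $\|Y_2^2r_-\|_2^2\le N^{1-c'}$ for all large $N$. Otherwise dyadic decomposition would give, along a subsequence, a popular number at most $sN^{-c}$. Therefore the pairs with $r(y-y')\le sN^{-c}$ contribute at most
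\[
 Z^{-2}\int r_-\cdot(\Phi*\Phi)\les(ZY_2)^{-2}\bigl(K^6+N^{1/2}\|Y_2^2r_-\|_2\bigr)
\]
to $\iint\omega$. This is smaller than $I$ by a fixed power of $N$. By \eqref{e10}, the other pairs form a set of measure $\les N^cI/s$. The Cauchy--Schwarz inequality now gives $\iint\omega^2\ges N^{-c}sI$. As $c$ is arbitrary,
\[
 sI\les\iint_{\Omega^2}\omega^2\le\int_\Omega\iint_{C_y^2}r(x-x')\,dx\,dx'\,dy
 \le\frac{s^2\mu(\Omega)}{Y_2^2}\int\Phi\nu_0\approx s^2I\int\Phi\nu_0.
\]
Here the second inequality holds because $\mu\{y'\in\Omega:x,x'\in C_{y'}\}\le r(x-x')$.
\end{proof}

Since $\widehat{\nu_0}\ge0$ and $0\le w\les1$, we have $\int\Phi\nu_0\les K^2+\int W\nu_0$. Also $1/s\ges Y_0\ges N/K$, so $\int W\nu_0\ges1/s$. By \eqref{e3}, there is $d<Q$ such that $\nu=\Pi_d\nu_0$ satisfies $\int G\nu\ges1/s$. Dyadic decomposition gives a symmetric set
\[
 X=\{Y\le G<2Y,\ v\le\nu<2v\}\quad\text{with}\quad Yv\mu(X)\ges1/s.
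\]
From $v\mu(X)\le4$ we obtain $Y\ges1/s\ges Y_0$. From $v^2\mu(X)\le\|\nu_0\|_2^2\les1/(s^2N)$ we obtain $Y^2\mu(X)\ges N$. Thus $(X,Y)$ is heavy, and so $Y\les Y_0$. We conclude that $Y\approx1/s$ and $v\mu(X)\approx1$. Properties 1 and 2 now follow from Claim \ref{c1}.

Finally, consider any two heavy pairs as in property 3, and let $\phi=Y_1Y_2\one_{X_1}*\one_{X_2}\le\Phi$. There is $Z'$ with $\min\{Z',V\}^2\mu\{Z'\le\phi<2Z'\}\ges N$. Then $Z'/(Y_1Y_2)$ is popular, and $Z'\les V$ by \eqref{e4}. Hence $V\ges sY_1Y_2\ges N^2/(K^2Y)$.
\end{proof}

\section{Proof of Lemma \ref{l2}}\label{s5}

We first show that the distribution of $m\theta$ has a majorant whose Fourier coefficients are small on the support of $w$. We then play this against the identity $u*u=u$.

\begin{proof}[Proof of Lemma \ref{l2}]
Suppose that $M\le M_1$ and $\E\min\{R_M,\lambda\}\ges\lambda$. Define the function $\zeta$ by
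\[
 \int\phi\,\zeta=\frac1{M\#\PP}\sum_{p\in\PP}\sum_{\substack{M\le m<2M\\p\nmid m}}\int\phi(m\theta)\nu(p\theta)\,d\theta
\]
for all bounded $\phi$. Then $0\le\zeta\le\|\nu\|_\infty\les Y$ and $\int\zeta\le4$. With $V=M\lambda$, Lemma \ref{l1}.1 gives
\begin{equation}\label{e11}
 \int\min\{|u|,V\}\,\zeta\ges\E\min\{R_M,\lambda\}\ges\lambda.
\end{equation}

\begin{claim}\label{c2}
We have $\|\zeta\|_w^2\les(1+K_0/M)\lambda^2/N$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c2}]
When $w(t)\ne0$, we have
\begin{equation}\label{e12}
 \widehat\zeta(t)=\frac1{\#\PP}\sum_{\substack{(b,p)\in\Z\times\PP\\pb=t}}\ \frac1M\sum_{\substack{M\le m<2M\\p\nmid m}}\widehat\nu(mb).
\end{equation}
We treat the two types of pairs from Lemma \ref{l6} separately.

Put $I_m=\sum_b\psi(b)\widehat\nu(mb)^2$. By \eqref{e8}, we have $\sum_b\psi(b)w(kb)\les N/P$ for every $k\in\N$. Using Lemma \ref{l1}.1, the positivity of $\Psi*\Pi_m\nu$ and the Cauchy--Schwarz inequality, we obtain
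\begin{align*}
 I_m&\le\int(\Psi*\Pi_m\nu)\,\Pi_m\nu\les\frac YN\int(\Psi*\Pi_m\nu)\,\Pi_{md}\Phi\\
 &\les\frac YN\Bigl(K^3+\sum_b\psi(b)\widehat\nu(mb)w(mdb)^2\Bigr)\les\frac YN\Bigl(K^3+\sqrt{I_mN/P}\Bigr).
\end{align*}
Since $K^3\le\lambda=Y/P$, it follows that $I_m\les Y\lambda/N$. For each $t$, only $O(\log N)$ pairs in \eqref{e12} have type $1$. Their contribution to $\|\zeta\|_w^2$ is therefore $\les P^{-1}\max_mI_m\les\lambda^2/N$.

For type $2$, the values of $\widehat\nu$ below $N^{-20}$ are negligible. So it suffices to replace $\widehat\nu$ in \eqref{e12} by $\sigma\one_H$, where $H=\{n\ne0:\sigma\le\widehat\nu(n)<2\sigma\}$ and $\sigma\ge N^{-20}$. Lemma \ref{l1}.2 gives $\#H\les Y/\sigma$. Fix $t$. For each prime $p$ that now contributes to \eqref{e12}, choose $m_p$ with $p\nmid m_p$ and $m_pt/p\in H$. These integers are distinct and form a dissociated set, because
\[
 \mathsf v_p(m_pt/p)<\mathsf v_p(t)\le\mathsf v_p(m_{p'}t/p')\quad\text{for }p'\ne p.
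\]
By Lemma \ref{l1}.2, the number of contributing primes is $\les1/\sigma$. Each $b$ occurs in $O(\log N)$ pairs of type $2$. The Cauchy--Schwarz inequality and Lemma \ref{l4}.2 thus bound the contribution to $\|\zeta\|_w^2$ by
\[
 \les\frac1{P^2\sigma}\sum_{b\ne0}\Bigl(\frac\sigma M\sum_{m=1}^{2M}\one_H(mb)\Bigr)^2
 \les\frac{\sigma\#H}{P^2M}\les\frac Y{P^2M}\le\frac{K_0}M\cdot\frac{\lambda^2}N.\qedhere
\]
\end{proof}

\smallskip
\noindent\emph{Case 1: $M\le K_0$.} We use the duality argument of Hal\'asz and Montgomery (see \cite{Montgomery}). By \eqref{e11}, there is $V'\le V$ such that $\zeta_1=\zeta\one_{\{|u|\ge V'\}}$ has integral $a\ges\lambda/V'\ge1/M$. Let $I=\int(W*\zeta_1)\zeta_1$. By \eqref{e5},
\[
 I\le\int(W*\zeta_1)\zeta\les Ka+I^{1/2}\|\zeta\|_w.
\]
Together with Claim \ref{c2}, this gives $I/a\les K+M\|\zeta\|_w^2\les K+K_0^2/L\les K$. Let $\zeta_2$ be the restriction of $\zeta_1$ to $\{W*\zeta_1\le2I/a\}$. Then $\int\zeta_2\ge a/2$, so $\int|u|\zeta_2\ges\lambda$.

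Let $\phi$ be a trigonometric polynomial with frequencies in the support of $w$. Using \eqref{e5} and $2|\phi(\theta)\phi(\theta')|\le|\phi(\theta)|^2+|\phi(\theta')|^2$, we get
\[
 \|\phi\zeta_2\|_w^2\le\int|\phi|^2(W*\zeta_2)\zeta_2\les K\int|\phi|^2\zeta_2.
\]
By Parseval's identity and the Cauchy--Schwarz inequality, $(\int|\phi|^2\zeta_2)^2\le\|\phi\zeta_2\|_w^2\sum_t|\widehat\phi(t)|^2/w(t)$. Hence
\begin{equation}\label{e13}
 \int|\phi|^2\zeta_2\les K\sum_{w(t)\ne0}\frac{|\widehat\phi(t)|^2}{w(t)}.
\end{equation}
Put $U(x)=\sum_tw(t)\widehat\zeta(t)e(tx)$, so that $W*\zeta\les K+|U|$. Applying \eqref{e13} to translates of $u$ and of $U$, we find that
\begin{equation}\label{e14}
 \int|u(\theta-y)U(\theta-y)|\,\zeta_2(\theta)\,d\theta\les KN^{1/2}\|\zeta\|_w\les KK_0^{1/2}\lambda\quad\text{for all }y\in\T.
\end{equation}
Since $u=u*u$, we have
\[
 \lambda\les\int|u|\zeta_2\le\iint|u(x)|\,|u(\theta-x)|\,\zeta_2(\theta)\,dx\,d\theta.
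\]
The points $x$ with $|U(x)|\le\lambda/L$ contribute $\les K(K+\lambda/L)$, because the integral over $\theta$ is at most $|u(x)|(W*\zeta)(x)$. For the other points, insert the factor $L|U(x)|/\lambda\ge1$ and substitute $x=\theta-y$. By \eqref{e14}, they contribute $\les LK^2K_0^{1/2}$. Both bounds are $\les\lambda N^{-\eps}$, a contradiction.

\smallskip
\noindent\emph{Case 2: $K_0\le M\le M_1$.} Now \eqref{e5} and Claim \ref{c2} give
\begin{equation}\label{e15}
 \int(W*f)\zeta\les K\|f\|_1+\lambda N^{-1/2}\|f\|_2\quad\text{for }f\ge0.
\end{equation}
Insert $|u|\le|u|*|u|$ into \eqref{e11} and decompose both factors dyadically. As $\min\{\cdot,V\}$ is subadditive, we obtain sets $X_i=\{Y_i\le|u|<2Y_i\}$ such that $\phi=Y_1Y_2\one_{X_1}*\one_{X_2}$ satisfies $\int\min\{\phi,V\}\zeta\ges\lambda$. For $i=1,2$ we have $\phi\le W*(Y_i\one_{X_i})$, so \eqref{e15} shows that $(X_i,Y_i)$ is heavy.

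Fix $0<c<\eps$, and let $X_-=\{x\in X_1:W*\one_{X_1}(x)\le N^{-c}\}$. By \eqref{e6}, we have $Y_1^2\mu(X_-)\les N^{1-c}$. By \eqref{e15} again, the function $\phi_+=Y_1Y_2\one_{X_1\setminus X_-}*\one_{X_2}$ still satisfies $\int\min\{\phi_+,V\}\zeta\ges\lambda$. For every $\theta$, we have
\begin{align*}
 N^{-c}\phi_+(\theta)&\le Y_1Y_2\int W(y)\,\mu\{x\in X_1\setminus X_-:\theta-x\in X_2,\ x-y\in X_1\}\,dy\\
 &\le\int W(y)\min\{\phi_+(\theta),\phi(\theta-y)\}\,dy.
\end{align*}
Multiplying by $V/\phi_+(\theta)$ when $\phi_+(\theta)>V$, we deduce that
\[
 \min\{\phi_+,V\}\le N^c\,W*\min\{\phi,V\}.
\]
Since $\|\phi\|_1\les K^2$, it follows from \eqref{e15} that
\[
 \lambda\les N^c\bigl(K^3+\lambda N^{-1/2}\|\min\{\phi,V\}\|_2\bigr).
\]
Here $K^3\ll\lambda N^{-3\eps}$, and $c$ is arbitrarily small. Thus $\int\min\{\phi,V\}^2\ges N$, and Lemma \ref{l1}.3 gives $V\ges N^2/(K^2Y)\approx L^5K_0N^{2\eps}$. This contradicts $V\le M_1\lambda=L^5K_0N^\eps$.
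\end{proof}

\section{Proof of Lemma \ref{l3}}\label{s6}

If large $m$ matter at a point $x$, then $x$ is close to fractions $r/b$ for many $b$. We show that these fractions mostly coincide. The spacing of Farey fractions then leads to a contradiction with $\|u\|_1\les K$.

\begin{proof}[Proof of Lemma \ref{l3}]
Suppose that $M_1\le M<Q$ and $\E\min\{R_M,\lambda\}\ges\lambda$. Then there is $X_1\subset X$ with $\mu(X_1)\approx\mu(X)$ such that
\begin{equation}\label{e16}
 \E\bigl(\min\{R_M,\lambda\}\mid x\bigr)\ges\lambda\quad\text{for all }x\in X_1.
\end{equation}
In this proof, $b$ and $b'$ are positive integers in the support of $\psi$. We give $b$ the weight $\psi_1(b)$, and $(b,b')$ the weight $\psi_1(b)\psi_1(b')$. Let $\rho_\delta(x)$ be the total weight of those $b$ with $\|bx\|\le\delta$.

\begin{claim}\label{c3}
There are $\delta\ge1/M$, $\Lambda\approx(\delta M)^2\lambda$ and $X_2\subset X_1$ with $\mu(X_2)\approx\mu(X)$ such that $\rho_\delta\ge\Lambda$ on $X_2$.
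\end{claim}

\begin{proof}[Proof of Claim \ref{c3}]
Given $x$ and $p\nmid m$, the point $m\theta$ is uniform among the solutions of $py=mx$. Since $|u|\le W$ and $\Psi\ge0$, we have
\begin{align*}
 \E(R_M\mid x)&\le\frac2M\sum_{0<|m|<4M}\Bigl(1-\frac{|m|}{4M}\Bigr)\Psi(mx)\\
 &\le8K_*+\frac4M\sum_b\psi_1(b)F_{4M}(bx)+\frac4M\sum_b\psi_2(b)\bigl(F_{4M}(bx)-1\bigr)+E_2(x),
\end{align*}
where $\|E_2\|_2\ll N^{-100}$. By Lemma \ref{l4}.2, \eqref{e7} and \eqref{e8}, the last two terms have squared $L^2$ norm $\les K^2N/(MP^2)\les N^{-\eps}\lambda^2\mu(X)$. So they are at most $\lambda N^{-\eps/4}$ outside a set of measure $\les N^{-\eps/2}\mu(X)$. On the rest of $X_1$, we have $M^{-1}\sum_b\psi_1(b)F_{4M}(bx)\ges\lambda$. Finally,
\[
 M^{-1}F_{4M}(y)\ll\sum_\delta(\delta M)^{-2}\one_{\{\|y\|\le\delta\}},
\]
where $\delta$ runs over the $O(\log N)$ numbers $2^j/M\le1$ with $j\ge0$. The pigeonhole principle gives the claim.
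\end{proof}

By \eqref{e8}, we may choose $\Sigma\approx N/P$ with $\sum_b\psi_1(b)\le\Sigma$. Put $\gamma=\Lambda/(100\Sigma)\le1/100$ and $T=\gamma/(2\delta)$. Then $T\le M$ and $T\approx\delta M^2/K_0\ges L$. In particular, $\delta<\gamma$.

Given $b$ and $b'$, write $g=\gcd(b,b')$ and $h=h(b,b')$, and let $\mathcal B(b,b')=\{x:\|bx\|,\|b'x\|\le\gamma\}$. For $x$ in this set, let $r,r'$ be the integers nearest to $bx,b'x$, and put
\[
 \Delta(x)=(rb'-r'b)/g.
\]
This integer does not depend on the real representative of $x$, and $|\Delta(x)|\le2\gamma h$. Its value determines $(r,r')$ up to multiples of $(b/g,b'/g)$. So each value is taken on at most $g$ arcs of length at most $2\gamma/(gh)$, and hence on a set of measure at most $2\gamma/h$. If $\Delta(x)=0$, then $r/b=r'/b'$ is a multiple of $1/g$. Therefore
\begin{equation}\label{e17}
 \|bx\|,\|b'x\|\le\delta\ \text{ and }\ \Delta(x)=0\quad\Longrightarrow\quad\|gx\|\le\delta/h.
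\end{equation}
Let $X_3$ be the set of $x\in X_2$ for which the pairs with $\|bx\|,\|b'x\|\le\delta$ and $\Delta(x)\ne0$ have total weight at least $\rho_\delta(x)^2/2$.

\begin{claim}\label{c4}
We have $\mu(X_3)\les N^{-2\eps}\mu(X)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c4}]
Let $\Omega=\{\rho_\gamma\ge\Lambda/2\}$ and $J=\lfloor1/(2\gamma)\rfloor$. Since $F_J(y)\ge J/3$ for $\|y\|\le\gamma$, we have
\[
 \rho_\gamma(x)\le\frac\Lambda4+\frac3J\sum_b\psi_1(b)\bigl(F_J(bx)-1\bigr).
\]
Lemma \ref{l4}.2 and \eqref{e8} therefore give
\begin{equation}\label{e18}
 \sum_{b,b'}\psi_1(b)\psi_1(b')\,\mu\bigl(\Omega\cap\mathcal B(b,b')\bigr)=\int_\Omega\rho_\gamma^2\les\frac{\gamma N}P.
\end{equation}

Let $k\in(T,2T]$ be prime. For $x\in X_3$, let $v_0=v_0(x,k)$ be the largest integer such that the multiples $b$ of $k^{v_0}$ with $\|bx\|\le\delta$ have weight at least $\rho_\delta(x)/2$. Let $X(b,b',k)$ be the set of $x\in X_3$ with
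\[
 \|bx\|,\|b'x\|\le\delta,\qquad\Delta(x)\ne0,\qquad\mathsf v_k(g)\le v_0(x,k).
\]
For fixed $x$, the last condition excludes pairs of total weight less than $\rho_\delta(x)^2/4$. Hence
\begin{equation}\label{e19}
 \sum_{b,b'}\psi_1(b)\psi_1(b')\,\mu\bigl(X(b,b',k)\bigr)\ge\Lambda^2\mu(X_3)/4.
\end{equation}

Fix $b,b',k$, and put $v=\mathsf v_k(g)$. Let $x\in X(b,b',k)$ and $z=kx+j/k^v$ with $j\in\Z$. Every multiple $n$ of $k^v$ with $\|nx\|\le\delta$ has $\|nz\|\le\gamma$. Thus $z\in\Omega\cap\mathcal B(b,b')$, and direct substitution gives $\Delta(z)=k\Delta(x)$. The $k$ translates $X(b,b',k)+j/k^{v+1}$ with $0\le j<k$ are disjoint, because $2\delta<1/k$ and one of $b,b'$ has valuation exactly $v$. Since the map $x\mapsto kx$ preserves $\mu$, it follows that
\[
 k\,\mu\bigl(X(b,b',k)\bigr)\le\mu\{z\in\Omega\cap\mathcal B(b,b'):\Delta(z)\ne0,\ k\mid\Delta(z)\}.
\]
Let $\ell=\lceil\log N\rceil$. As $\sum_{T<k\le2T}1/k\le1$, at most $4\gamma h/\ell!$ nonzero integers in $[-2\gamma h,2\gamma h]$ have $\ell$ or more distinct prime divisors in $(T,2T]$. The function $\Delta$ takes such values on a set of measure at most $8\gamma^2/\ell!$. Summing over the primes $k$, we obtain
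\[
 \sum_k\mu\bigl(X(b,b',k)\bigr)\le\frac\ell T\,\mu\bigl(\Omega\cap\mathcal B(b,b')\bigr)+\frac1{\ell!}.
\]
The last term is smaller than any fixed power of $N$. There are $\approx T$ primes $k$, so \eqref{e18} and \eqref{e19} give $T\Lambda^2\mu(X_3)\les\gamma N/(TP)$. By the definitions of $T$ and $\gamma$ and by \eqref{e7},
\[
 \mu(X_3)\les\frac{\delta^2N^2}{P^2\Lambda^3}\les\frac N{M^2\lambda}\,\mu(X)\le N^{-2\eps}\mu(X).\qedhere
\]
\end{proof}

\begin{claim}\label{c5}
If $g\in\N$ has $\les K^2$ prime divisors and $0<\eta<1/2$, then
\[
 \lambda\,\mu\{x\in X_1:\|gx\|\le\eta\}\les K\Bigl(\frac1{PM}+\eta\Bigr).
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{c5}]
Let $\Theta_p$ be the set of $\theta\in\T$ such that $|g\theta-i/p|\le\eta/p$ for some integer $i$ with $p\nmid i$. If $\|gx\|\le\eta$ and $p\nmid g$, then all but one of the solutions of $p\theta=x$ lie in $\Theta_p$. So, given such an $x$, the probability that $\theta\notin\Theta_p$ is $\les K^2/P\le L^{-1/2}$. By \eqref{e16}, we have $\E(R_M\one_{\Theta_p}(\theta)\mid x)\ges\lambda$ if also $x\in X_1$. Integrating over $x$ gives
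\begin{equation}\label{e20}
 \lambda\,\mu\{x\in X_1:\|gx\|\le\eta\}\les\frac1{PM}\sum_{p\in\PP}\sum_{\substack{M\le m<2M\\p\nmid m}}\int_{\Theta_p}|u(m\theta)|\,d\theta.
\end{equation}
Let $y$ be uniform in $[0,(2M)!)$. Each $y/m$ is then uniform modulo $1$. So the double sum in \eqref{e20} equals $\E\,|u(y)|\mathcal N(y)$, where $\mathcal N(y)$ counts the pairs $(p,m)$ in that sum with $y/m\in\Theta_p$.

Write $gy=n+\xi$ with $n\in\Z$ and $0\le\xi<1$. The variables $n$ and $\xi$ are independent, and $n$ is uniform modulo $(2M)!$. If $(p,m)$ is counted by $\mathcal N(y)$, with corresponding integer $i$, then $j=mi-pn$ satisfies
\[
 p\nmid j,\qquad|\xi-j/p|\le2M\eta/P,\qquad m\mid j+pn.
\]
The reduced fractions $j/p$ are at least $1/(4P^2)$ apart. For fixed $\xi$, there are thus $O(1+PM\eta)$ pairs $(j,p)$ satisfying the first two conditions. Fix an integer $q\ge2$. For each such pair, the number of $m<2M$ with $p\nmid m$ and $m\mid j+pn$ has $q$th moment in $n$ at most
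\[
 \sum_{m_1,\dots,m_q<2M}\frac1{\lcm(m_1,\dots,m_q)}\le\sum_{l\le(2M)^q}\frac{\tau(l)^q}l\les1.
\]
By Minkowski's inequality, $(\E\,\mathcal N^q)^{1/q}\les1+PM\eta$. Since $\|u\|_{q/(q-1)}\les KN^{1/q}$ and $q$ is arbitrary, H\"older's inequality gives $\E\,|u|\mathcal N\les K(1+PM\eta)$. The claim follows from \eqref{e20}.
\end{proof}

By Claim \ref{c4}, we have $\mu(X_2\setminus X_3)\approx\mu(X)$. For each $x\in X_2\setminus X_3$, \eqref{e17} shows that the pairs $(b,b')$ with $\|gx\|\le\delta/h$ have weight at least $\Lambda^2/2$. Lemma \ref{l5} allows us to apply Claim \ref{c5} to every pair, with $\eta=\delta/h$. Summing with weights and using Lemma \ref{l4}.2 and \eqref{e8}, we obtain
\[
 \lambda\Lambda^2\mu(X)\les K\sum_{b,b'}\psi_1(b)\psi_1(b')\Bigl(\frac1{PM}+\frac\delta{h(b,b')}\Bigr)
 \les K\Bigl(\frac{N^2}{P^3M}+\frac{\delta N}P\Bigr).
\]
Since $\Lambda^2\mu(X)\approx(\delta M)^4N/P^2$ and $\delta M\ge1$, this gives
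\[
 \lambda\les\frac{KN}{PM}+\frac{KP}M\les\frac{KK_0}M\,\lambda+KL^2\les\lambda N^{-\eps},
\]
where we used \eqref{e7} and $M\ge L^2$. This contradiction proves the lemma.
\end{proof}

\end{document}
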